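\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}

\def\AA{{\mathbb A}} \def\CC{{\mathbb C}} \def\FF{{\mathbb F}}
\def\PP{{\mathbb P}} \def\QQ{{\mathbb Q}} \def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}} \def\bG{{\mathbf G}} \def\bZ{{\mathbf Z}}
\def\CF{{\mathcal F}} \def\CG{{\mathcal G}} \def\CK{{\mathcal K}}
\def\CM{{\mathcal M}} \def\CN{{\mathcal N}} \def\CP{{\mathcal P}}
\def\CV{{\mathcal V}} \def\CX{{\mathcal X}} \def\oX{{\overline X}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tor}{\mathrm{tor}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
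\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\it Proof.\ }}{\hfill$\Box$\medskip}

\begin{document}

\title{The first homology of congruence ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Bergeron and Venkatesh conjecture that the torsion in the homology of congruence covers of a compact ball quotient grows subexponentially in the degree of the cover. We prove this for first integral homology in complex dimension at least four, with a power saving and for arbitrary congruence subgroups. In dimension at least three we also prove a power saving for the first mod $l$ Betti number, uniformly in the prime $l$. The proofs compare the reductions of a unitary Shimura variety at a split prime and at an inert prime.

\section{Introduction}

The rational homology of congruence covers of a compact locally symmetric space can be estimated by harmonic analysis. For quotients of the complex ball one has the following.

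\begin{theorem}[\cite{ABB}] \label{thm:abb}
Let $n\geq 2$, and let $\Gamma_0$ be a cocompact congruence lattice in $\SU(n,1)$. There is a $\delta>0$ such that every congruence subgroup $\Gamma$ of index $V$ in $\Gamma_0$ satisfies $\dim H_1(\Gamma,\QQ)\ll V^{1-\delta}$.
\end{theorem}

Much less is known with integral or finite coefficients. A finite presentation of $\Gamma_0$ shows that $\log|H_1(\Gamma,\ZZ)_{\tor}|$ and $\dim H_1(\Gamma,\FF_l)$ are $O(V)$, and the problem is to show that they are $o(V)$. For the torsion this is predicted by Bergeron and Venkatesh (\cite{BV}, Conjecture 1.3), along every decreasing sequence of congruence subgroups with trivial intersection. For the mod $l$ Betti number it is a case of L\"uck's approximation problem in positive characteristic~\cite{Lu}. There is no formal reason for it to hold, since mod $l$ and rational homology can grow at different rates even in nonpositive curvature~\cite{AOS}.

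For lattices of higher rank there has been a great deal of progress~\cite{AGN,ABFG,Fr}. In particular Fr\k{a}czyk, Mellick and Wilkens~\cite{FMW} prove sublinear growth of the first mod $l$ Betti number, and Slutsky~\cite{Sl} has recently treated the torsion in first homology. These arguments depend on the rank being at least two. For ball quotients, Iwasawa theory~\cite{CE} and Scholze's vanishing theorem~\cite{Sc} bound the mod $l$ Betti numbers in the tower of principal congruence subgroups of $l$-power level. They do not apply to groups such as $\Gamma_0(N)$ or $\Gamma_1(N)$ with $N$ a growing prime.

Our main results (Theorems~\ref{thm:main1} and~\ref{thm:main2}) are the integral analogues of Theorem~\ref{thm:abb}. For every cocompact congruence lattice $\Gamma_0$ in $\SU(n,1)$ they give a $\delta>0$ such that
\begin{align*}
\dim H_1(\Gamma,\FF_l)&\ll V^{1-\delta} && \text{if } n\geq 3,\\
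\log |H_1(\Gamma,\ZZ)_{\tor}|&\ll V^{1-\delta} && \text{if } n\geq 4.
\end{align*}
Here $\Gamma$ is any congruence subgroup of $\Gamma_0$. The constants are independent of $l$, which may divide the level, and lattices coming from division algebras are included.

The proof uses two auxiliary primes. In section~\ref{sec:split} we reduce a Shimura variety with parahoric level structure at a split prime $p$. The first cohomology of the special fiber injects into that of one of its two pieces, and on this piece the degeneracy maps are related by Frobenius. It follows that a certain set of about $p^{2n-2}$ Hecke translates of a homology class spans a module with only about $p^n$ generators. To exploit this we need a small, Hecke-stable supply of homology classes. We find one in section~\ref{sec:inert}: at an inert prime $q$, the Fermat curves in the supersingular locus carry almost all of $H_1$, and there are about $V$ of them. In section~\ref{sec:cover} we cover the set of these curves efficiently by sets of Hecke translates, with $p$ a small power of $V$. Section~\ref{sec:proof} completes the proofs, using a group-theoretic estimate from the Appendix.

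Several cases remain open. When $n=2$ the exponents $2n-2$ and $n$ agree, and the method gains nothing. When $n=3$ the supersingular locus is a curve, so it supplies generators for $H_1$ but not the relations that we need to bound the torsion. We also do not treat higher homology, nontrivial coefficient systems, or noncompact quotients.

\section{Unitary Shimura varieties} \label{sec:basic}

Let $F$ be a totally real field and $E/F$ a CM extension, with Galois closure $\tilde E$ over $\QQ$. Let $B$ be a central simple $E$-algebra with a positive involution, and $\CV$ a finite $B$-module with a compatible nondegenerate alternating pairing, as in~\cite{Ko}. Let $\bG$ be the group of $B$-linear similitudes of $\CV$, let $\bZ$ be its center, and let $G$ be its derived group. Then $G$ is the restriction of scalars of a simply connected group $G_1$ over $F$. We assume that $G$ is anisotropic and that
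$$G(\RR)\cong\SU(n,1)\times\SU(n+1)^{[F:\QQ]-1},\qquad n\geq2.$$
The cocompact congruence lattices in $\SU(n,1)$ are the groups $G(\QQ)\cap U$ obtained in this way, with $U$ compact open in $G(\AA_f)$. Fix one, $\Gamma_0=G(\QQ)\cap U_0$. {\em All implied constants depend only on these data.} We use strong approximation and other standard facts from~\cite{PlR} freely.

For neat compact open $K\subset\bG(\AA_f)$, let $X_K$ be the complex moduli space of~\cite{Ko}, a finite disjoint union of copies of the Shimura variety of $\bG$. If $K'\subset hKh^{-1}$, right translation by $h$ gives a map $R_h:X_{K'}\to X_K$. A prime $r>3$ is {\em good} for $K$ if the moduli datum is unramified at $r$ and $K=K_rK^r$, with $K_r$ the hyperspecial stabilizer of a self-dual lattice. Given such an $r$ and an isomorphism $\CC\cong\overline\QQ_r$, the space $X_K$ has a smooth projective model $\CX_K$ over $W(\overline\FF_r)$~\cite{Ko,La}, with special fiber $\oX_K$. For $l\neq r$ we identify the $l$-adic and $l$-power torsion cohomology of $X_K$ with that of $\oX_K$. This is compatible with Hecke maps away from $r$. In any characteristic, $H_1(-,\ZZ_l)$ means the Pontryagin dual of $H^1(-,\QQ_l/\ZZ_l)$.

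We call a prime {\em split} if its Frobenius in $\Gal(\tilde E/\QQ)$ is trivial, and {\em inert} if its Frobenius is complex conjugation. In both cases the prime splits completely in $F$.

We next fix a base level. Put $e=2(n+1)!\,[\tilde E:F]$. For a finite place $v$ of $F$, let $\CN_v$ be the subgroup of $G_1(F_v)$ generated by the $e$-th powers of semisimple elements. It is open and normal, so it is all of $G_1(F_v)$ if $G_1$ is isotropic at $v$. Thus the restricted product $\CN$ of the $\CN_v$ is open in $G(\AA_f)$. Choose a compact open $K_*=\prod_r K_{*,r}$ in $\bG(\AA_f)$ that stabilizes a lattice in $\CV$, acts trivially on it modulo $3$, and satisfies
$$U_*:=K_*\cap G(\AA_f)\subset U_0\cap\CN.$$
Put $\Gamma_*=G(\QQ)\cap U_*$.

From now on, except in the statements of the main theorems, $\Gamma=G(\QQ)\cap U$ with $U$ open of index $V\geq 2$ in $U_*$. Let $N$ be the level of $U$ with respect to our lattice. Then
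\begin{equation} \label{eq:level}
V\leq N^{O(1)},\qquad N\leq V^{O(1)}.
\end{equation}
The first inequality is clear, and the second is Lubotzky's comparison of level and index (\cite{LS}, \S6.1). Let $\Sigma$ be the set of primes that divide $N$ or are not good for $K_*$. Put $Z_*=\bZ(\QQ_\Sigma)\cap K_*$, choose a torsion-free open subgroup $Z'$ of $Z_*$, and set
$$K=U_\Sigma Z'\times K_*^\Sigma.$$
Then $K\cap G(\AA_f)=U$, and all primes outside $\Sigma$ are good for $K$.

\begin{lemma} \label{lem:components}
The identity component $X^0$ of $X_K$ has fundamental group $\Gamma$. If $t$ is the number of its distinct translates under $Z_*$, then $[K_*:K]\leq tV^{1+o(1)}$.
\end{lemma}
\begin{proof}
Let $\nu:\bG\to D=\bG/G$ be the quotient map, which is given by the reduced norm and the similitude factor. For an element of $D(\QQ)\cap\nu(K_*)$, both are roots of unity congruent to $1$ modulo $3$, so this group is trivial. This gives the first claim, and shows that $t=[\nu(Z_*K):\nu(K)]$. Hence $[K_*:K]=tV[\nu(K_*):\nu(Z_*K)]$. Since $\bZ\to D$ is an isogeny, the last index is at most $\exp(O(|\Sigma|))$, which is $V^{o(1)}$ by (\ref{eq:level}).
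\end{proof}

We will often use the following form of Artin vanishing. If $Y$ is smooth and affine of pure dimension $d$ over an algebraically closed field in which $l$ is invertible, then $H^i_c(Y,\ZZ/l^k)=0$ for $i<d$.

\section{Reduction at a split prime} \label{sec:split}

Let $p\notin\Sigma$ be split, and let $A=\ZZ/l^k$ with $l\neq p$. The universal $p$-divisible group on $\CX_K$ decomposes according to the places of $E$ above $p$. After Morita equivalence one factor, $\CG$, has height $n+1$ and dimension one. The conjugate factor is dual to $\CG$, and the others are \'etale or multiplicative. Let $\oX^{(h)}\subset\oX_K$ be the locus where $\CG$ has \'etale height $h$. These are the Ekedahl--Oort strata. The stratum $\oX^{(h)}$ is smooth of pure dimension $h$ (\cite{HT}, III.4), and it is affine~\cite{Bo,GK}.

Given a point $x$ of $\CX_K$ over any base and a finite flat subgroup $W\subset\CG$, we get a new point $x_W$ by replacing $\CG$ with $\CG/W$, changing the conjugate factor dually, and leaving the other factors alone. In characteristic $p$ the kernel of Frobenius thus gives an endomorphism $\Phi(x)=x_{\ker\Fr}$ of $\oX_K$. Let $\varphi=\Phi^*$, an endomorphism of $H^1(X_K,A)$.

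Let $\CP$ be the moduli space of pairs $(x,W)$ with $W\subset\CG[p]$ of order $p^2$. Let $\CP'$ be the moduli space of triples $(x,a,W)$, where in addition $a\subset W$ has order $p$. These are models with parahoric level structure, and their local structure depends only on $\CG$; see~\cite{RZ}, Chapter 3, and~\cite{He}, section 3. Both are regular, proper and flat over $W(\overline\FF_p)$. The special fiber $\overline\CP$ is the union of two smooth divisors. One of them is the locus $P_0$ where $\Lie\CG\to\Lie(\CG/W)$ vanishes, that is, where $W\supset\ker\Fr$.

A one-dimensional $p$-divisible group over an algebraically closed field has only finitely many subgroups of a given order. So the forgetful maps $\CP'\to\CP\to\CX_K$ are finite, and by regularity they are flat. The first has degree $p+1$.

\begin{lemma} \label{lem:inject}
Let $P_0^{\rm ord}$ be the part of $P_0$ over $\oX^{(n)}$. Then $H^1(\overline\CP,A)\to H^1(P_0^{\rm ord},A)$ is injective.
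\end{lemma}
\begin{proof}
The complement $Q$ of $P_0$ in $\overline\CP$ is the locus where $W$ is \'etale. Let $Q_h$ be its part over $\oX^{(h)}$, which is empty unless $h\geq2$. Over $\oX^{(h)}$ the group $\CG$ has a connected--\'etale sequence, and the order of the connected part of $W$ is locally constant. So $Q_h$ is finite over $\oX^{(h)}$.

Sending $W$ to its image in the \'etale quotient of $\CG[p]$ maps $Q_h$ to the finite \'etale cover of $\oX^{(h)}$ that classifies subgroups of order $p^2$ in this quotient. This map is finite. It is bijective on geometric points, because the connected--\'etale sequence splits uniquely over a perfect field. Thus $Q_h$ is universally homeomorphic to a smooth affine scheme of dimension $h\geq 2$, and $H^1_c(Q_h,A)=0$.

It follows that $H^1_c(Q,A)=0$, so $H^1(\overline\CP,A)$ injects into $H^1(P_0,A)$. Finally $P_0$ is smooth of pure dimension $n$ and finite over $\oX_K$. Hence $P_0^{\rm ord}$ is dense in it, and restriction to $P_0^{\rm ord}$ is injective on $H^1$.
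\end{proof}

The factor $\CG$ corresponds to a factor $\GL_{n+1}(\QQ_p)$ of $\bG(\QQ_p)$. Let $K(p)$ be the kernel of the resulting map $K\to\GL_{n+1}(\FF_p)$. For each subspace $W$ of $p^{-1}\ZZ_p^{n+1}/\ZZ_p^{n+1}$, choose $h_W\in\GL_{n+1}(\QQ_p)$ taking $\ZZ_p^{n+1}$ to the preimage of $W$. Then $R_{h_W}:X_{K(p)}\to X_K$ is the map $x\mapsto x_W$. Write $\PP$ and $\Gr$ for the sets of subspaces of dimension one and two. We have $|\PP|\leq 2p^n$ and $|\Gr|\geq p^{2n-2}$.

\begin{proposition} \label{prop:relation}
For $c\in H^1(X_K,A)$ and $W\in\Gr$, we have in $H^1(X_{K(p)},A)$
$$p\,R_{h_W}^*c=\sum_{a\in\PP,\ a\subset W}R_{h_a}^*(\varphi c)\;-\;R_1^*(\varphi^2c).$$
\end{proposition}
\begin{proof}
This is a computation of Eichler--Shimura type. By proper base change we may regard $c$, $\varphi c$ and $\varphi^2c$ as classes on $\CX_K$. Consider the class
$$\xi=\operatorname{tr}_{\CP'/\CP}(x_a^*\varphi c)-x^*\varphi^2c-p\,x_W^*c\ \in\ H^1(\CP,A)=H^1(\overline\CP,A).$$
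Here tr is the trace for a finite flat map. It commutes with base change, and its composite with pullback is multiplication by the degree (\cite{SGA}, XVII.6.2.3).

Over $P_0^{\rm ord}$ the group $W$ is an extension of an \'etale group of order $p$ by $\ker\Fr$. The preimage of $P_0^{\rm ord}$ in $\CP'$ is therefore the disjoint union of the locus where $a=\ker\Fr$, of degree one, and the locus where $a$ is \'etale, of degree $p$. On the first locus $\Phi(x_a)=\Phi^2(x)$. On the second, $W/a$ is the kernel of Frobenius on $\CG/a$, so $\Phi(x_a)=x_W$. Hence $\xi$ vanishes on $P_0^{\rm ord}$, and $\xi=0$ by Lemma~\ref{lem:inject}.

Now pull $\xi$ back along the map $X_{K(p)}\to\CP$ defined by $W$. The cover $\CP'$ splits there, with sheets indexed by the lines $a\subset W$, and we obtain the formula.
\end{proof}

Define $\rho:\ZZ[\Gr]\to\ZZ[\PP]$ by $\rho(W)=\sum_{a\subset W}a$.

\begin{corollary} \label{cor:radon}
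If $\sum n_WW\in\ker\rho$, then $\sum n_W(R_{h_W})_*$ is the zero map from $H_1(X_{K(p)},\ZZ_l)$ to $H_1(X_K,\ZZ_l)$.
\end{corollary}
\begin{proof}
Taking degrees shows that $\sum n_W=0$. The proposition then gives $p\sum n_WR_{h_W}^*c=0$ for every $c$ and $k$. Divide by $p$ and dualize.
\end{proof}

\section{Reduction at an inert prime} \label{sec:inert}

Let $q\notin\Sigma$ be inert, and let $A=\ZZ/l^k$ with $l\neq q$. Under the isomorphism $\CC\cong\overline\QQ_q$, the real place where $G_1$ is indefinite determines a place $v$ of $F$ above $q$. Every place above $q$ arises for some choice of isomorphism. The factor at $v$ of the universal $q$-divisible group has signature $(1,n)$, up to conjugation, and the other factors are rigid. We recall the resulting structure of $\oX_K$.

\begin{enumerate}
\item There are closed subsets $\oX_K=Z_n\supset\dots\supset Z_0\supset Z_{-1}=\emptyset$ such that each $Z_j\setminus Z_{j-1}$ is an Ekedahl--Oort stratum, smooth and affine of pure dimension $j$. The supersingular locus is $Z_m$, where $m=\lfloor n/2\rfloor$~\cite{BW,VW,Bo,GK}.

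\item Let $\CM$ be the Rapoport--Zink space, with its group $J$ of quasi-isogenies. The completion of $\CX_K$ along $Z_m$ is a disjoint union of boundedly many formal schemes
$$I(\QQ)\backslash\CM\times\bG(\AA_f^q)/K^q.$$
Here $I$ is an inner form of $\bG$, compact modulo center at infinity, with $I(\AA_f)=J\times\bG(\AA_f^q)$. The tubes over $Z_m$ at deeper level at $q$ are uniformized in the same way by the Rapoport--Zink tower, compatibly with all Hecke maps (\cite{RZ}, 6.30 and 6.36). To lighten notation we write the union as if it had one term; the terms are all treated alike.

\item The group $J$ is transitive on $\pi_0(\CM)$~\cite{CKV}. Each reduced connected component is a locally finite union of smooth projective irreducible varieties $Y_\Lambda$, indexed by vertex lattices $\Lambda$, and each point lies on a unique smallest $Y_\Lambda$. The group $J$ is transitive on the $Y_\Lambda$ of a given dimension. The poset of vertex lattices realizes a Bruhat--Tits building. If $\dim Y_\Lambda=j$, the lattices properly contained in $\Lambda$ form the spherical building of $\SU_{2j+1}(\FF_q)$, and the complement of their varieties in $Y_\Lambda$ is an affine Deligne--Lusztig variety~\cite{VW}.
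\end{enumerate}

The variety $Y_\Lambda$ of dimension $j$ classifies the $j$-dimensional subspaces of $\overline\FF_q^{\,2j+1}$ that are totally isotropic for the form $(y,z)=\sum y_iz_i^q$. For $j=1$ this is the Fermat curve of degree $q+1$, of genus $q(q-1)/2$. Fix one such curve $C\subset\CM$, and let $J_C$ be its stabilizer, a compact open subgroup of $J$. For $x=(g_q,g^q)\in I(\AA_f)$ define
$$f_x:C\to\oX_K,\qquad z\mapsto[g_qz,g^q].$$
Up to an automorphism of $C$, this map depends only on the class $[x]$ of $x$ in the finite set
$$\CF_K=I(\QQ)\backslash I(\AA_f)/J_CK^q.$$
The maps $f_x$ exist at every level prime to $q$, and $R_h\circ f_x=f_{xh}$ for $h\in\bG(\AA_f^q)$.

Because of the level structure at $3$, the group $I(\QQ)$ meets every conjugate of $J_CK_*^q$ trivially. The mass formula gives $|\CF_{K_*}|\leq q^{O(1)}$, since only its local factor at $q$ depends on $q$. Hence
\begin{equation} \label{eq:mass}
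|\CF_K|\leq q^{O(1)}[K_*:K].
\end{equation}

Our aim is to show that the curves $f_x$ carry almost all of $H_1$. We start with a surface $Y=Y_\Lambda$, which is the variety of lines on the Fermat threefold of degree $q+1$. Call a point or line of this threefold {\em rational} if it is defined over $\FF_{q^2}$. The curves $Y_{\Lambda'}\subset Y$ are the curves $C_u$ of lines through the rational points $u$. The next lemma is closely related to Cheng's description~\cite{Ch} of the Albanese variety of $Y$, which uses the same curves.

\begin{lemma} \label{lem:surface}
For each rational point $u$ there is a morphism $\pi_u:Y\to C_u$. If $u'\neq u$, its restriction to $C_{u'}$ is constant when $(u,u')=0$ and is an isomorphism otherwise. For each rational line $\Pi$, the inclusions and the maps $\pi_u$ induce isomorphisms
$$\bigoplus_{u\in\Pi}H_1(C_u,\ZZ_l)\longrightarrow H_1(Y,\ZZ_l)\longrightarrow\bigoplus_{u\in\Pi}H_1(C_u,\ZZ_l),$$
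where $u$ runs over the rational points of $\Pi$.
\end{lemma}
\begin{proof}
A line on the threefold that is not contained in $u^\perp$ meets $u^\perp$ in a point $y\neq u$, and we send it to the line $uy$. This rational map from a smooth surface to a curve of positive genus extends to a morphism $\pi_u$. If $(u,u')=0$, it takes a general line through $u'$ to $uu'$. Otherwise it takes $u'y$ to $uy$, for $y$ on the Fermat curve in $\{u,u'\}^\perp$. This proves the first claim.

The lines that meet the plane $\Pi^\perp$ form a hyperplane section $H$ of $Y$ in its Pl\"ucker embedding. The isotropic points of $\Pi^\perp$ are the points of $\Pi$. If $y\in\Pi$ is not rational, the conditions $(y,z)=(z,y)=0$ are independent and cut out $\Pi^\perp$, so $\Pi$ is the only line on the threefold through $y$. Thus $H$ is set-theoretically the union of the $C_u$ for $u\in\Pi$, and any two of these meet only in the point $\Pi$.

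Since $Y\setminus H$ is a smooth affine surface, $H^1(Y,A)$ injects into $H^1(H,A)=\bigoplus_u H^1(C_u,A)$. So the first map of the lemma is surjective. The composite of the two maps is diagonal. Each $\pi_u$ has a section, so each diagonal entry is surjective, and therefore bijective.
\end{proof}

\begin{lemma} \label{lem:rz}
An $A$-torsor on $\CM_{\rm red}$ that is trivial on every curve $Y_\Lambda$ is trivial.
\end{lemma}
\begin{proof}
Suppose that the torsor is trivial on each $Y_\Lambda$ in a downward closed set of vertex lattices. Its sections over these varieties form an $A$-torsor on the corresponding poset. If the poset is simply connected we can choose compatible sections, and they trivialize the torsor on the union.

By Lemma~\ref{lem:surface} the torsor is trivial on the $Y_\Lambda$ of dimension at most two. If $\dim Y_\Lambda\geq3$, the spherical building in (3) is simply connected. By induction the torsor is trivial on the union of the smaller $Y_{\Lambda'}$, and by Artin vanishing it is trivial on $Y_\Lambda$. The lemma follows because the Bruhat--Tits building is contractible.
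\end{proof}

For a finite place $w$ of $F$, call $c\in H^1(X_K,A)$ {\em $w$-invariant} if $R_h^*c=R_1^*c$ on $X_{K\cap hKh^{-1}}$ for every $h\in G_1(F_w)$.

\begin{proposition} \label{prop:invariance}
Let $c\in H^1(X_K,A)$.
\begin{enumerate}
\item[(a)] If $f_x^*c=0$ for all $x$, then $c$ is $v$-invariant.
\item[(b)] If $c$ is $w$-invariant for some $w$ above a good prime other than $q$, then $f_x^*c=0$ for all $x$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $h\in G_1(F_v)$ and $K'=K\cap hKh^{-1}$. We first show that $H^1(X_{K'},A)$ injects into the cohomology of the tube over $Z_m$ in $X_{K'}$.

Let $\Psi$ be the complex of nearby cycles on $\oX_K$ of the local system $(R_1)_*A$. Its cohomology is that of $X_{K'}$, and $\Psi[n]$ is perverse~\cite{Il}. Restriction to the complement of an affine open subset takes ${}^pD^{\geq j}$ into ${}^pD^{\geq j-1}$, so $\Psi|_{Z_j}$ lies in ${}^pD^{\geq j}$. Hence $H^i_c(Z_j\setminus Z_{j-1},\Psi)=0$ for $i<j$. (For both steps see~\cite{BBD}, 4.1; by d\'evissage it suffices to treat $A=\FF_l$.) Since $m\geq1$, we get $H^1_c(\oX_K\setminus Z_m,\Psi)=0$. So $H^1(X_{K'},A)$ injects into $H^1(Z_m,\Psi)$, which is the first cohomology of the tube (\cite{Be}, \S3).

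Now view $c$ as a torsor on $\CX_K$. By Lemma~\ref{lem:rz}, its restriction to the completion along $Z_m$ is pulled back from an $I(\QQ)$-equivariant torsor on the discrete set $\pi_0(\CM)\times\bG(\AA_f^q)/K^q$. The element $h$ has similitude factor one and does not affect the factors away from $v$. So the two maps from level $K'$ of the Rapoport--Zink tower to $\pi_0(\CM)$, given by $1$ and by $h$, coincide. Therefore $R_h^*c$ and $R_1^*c$ agree on the tube, and hence are equal.

(b) The function $x\mapsto f_x^*c\in H^1(C,A)$ on $I(\AA_f)$ is locally constant, left invariant under $I(\QQ)$, and right invariant under the noncompact group $G_1(F_w)$. By strong approximation it is right invariant under $I^{\rm der}(\AA_f)$. So $f_x^*c$ is fixed by $J_C\cap I^{\rm der}(\QQ_q)$, and thus by $\SU_3(\FF_q)$. In the affine model $y^q+y=z^{q+1}$ of $C$, this group contains the translations of $y$. They form a group of order $q$ with quotient curve of genus zero. As $l\neq q$, they fix no nonzero class.
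\end{proof}

For a set $S$ of finite places of $F$, let $G_S$ be the restricted product of the $G_1(F_w)$ for $w\in S$.

\begin{definition} \label{def:inv}
A character $c:\Gamma\to\QQ/\ZZ$ is {\em Hecke-invariant} if there is a set $S$, consisting of all but finitely many of the places above inert primes, such that $c(\eta^{-1}\gamma\eta)=c(\gamma)$ for all $\eta\in G(\QQ)\cap G_SU$ and all $\gamma\in\Gamma\cap\eta\Gamma\eta^{-1}$.
\end{definition}

We show in the Appendix (Theorem~\ref{thm:appendix}) that these characters form a group of order $V^{O(1)}$.

Let $M_l\subset H_1(X_K,\ZZ_l)$ be the sum of the submodules $(f_x)_*H_1(C,\ZZ_l)$. It is the direct sum of its parts on the connected components of $X_K$, and $Z_*$ permutes these parts. Let $M_l^0\subset H_1(\Gamma,\ZZ_l)$ be the part on $X^0$. Then $M_l$ has a direct summand isomorphic to $(M_l^0)^t$.

\begin{corollary} \label{cor:coker}
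We have $\prod_{l\neq q}[H_1(\Gamma,\ZZ_l):M_l^0]\leq V^{O(1)}$.
\end{corollary}
\begin{proof}
It suffices to show that a character $c:\Gamma\to A$ that kills $M^0_l$ is Hecke-invariant. Extend $c$ by zero to a class on $X_K$. It is $v$-invariant by (a). Applying (b) and then (a) at other inert primes, we see that $c$ is $w$-invariant for all $w$ in the set $S$ of places above inert primes outside $\Sigma\cup\{q,l\}$.

Let $h$ be a finite product of elements at distinct places of $S$. Then $K\cap hKh^{-1}\subset h'Kh'^{-1}$ for every partial product $h'$. Applying invariance one place at a time gives $R_h^*c=R_1^*c$ on $X_{K\cap hKh^{-1}}$. If $\eta\in G(\QQ)\cap hU$, then $R_h$ induces $\gamma\mapsto\eta^{-1}\gamma\eta$ on the fundamental groups of the identity components. So $c$ is Hecke-invariant.
\end{proof}

\section{Covering by Hecke translates} \label{sec:cover}

Let $p\notin\Sigma$ be split and $q\notin\Sigma$ inert. We wish to cover $\CF_K$ by few sets of the form
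$$B(x)=\{[xh_W]:W\in\Gr\}.$$
The point is to show that the elements $[xh_W]$ are usually distinct. For arbitrary $U$ this rests on an estimate of Finis and Lapid.

Fix a lattice in $\Lie G$ whose completion is stable under $U_*$. For $y\in U_*$ and a prime $r$, let $\lambda_r(y)$ be the supremum of the integers $\lambda$ with the following property: for some nonzero ideal of $\Lie G\otimes\QQ_r$, the map $\Ad(y_r)-1$ takes the projection of the $r$-adic lattice to this ideal into $r^\lambda$ times the lattice.

\begin{theorem}[\cite{FL1}, \S5; \cite{FL2}, Lemma 3.8] \label{thm:FL}
There are $\epsilon,\epsilon'>0$ such that, for every open $U\subset U_*$ of level $N=\prod r^{n_r}$ and every $y\in U_*$,
$$\operatorname{vol}\{k\in U_*:k^{-1}yk\in U\}\ll\prod_{r\mid N,\ \lambda_r(y)<\epsilon'n_r}r^{-\epsilon n_r}.$$
In particular this volume is $\ll N^{-\epsilon}\prod_{r\mid N}r^{\epsilon\lambda_r(y)/\epsilon'}$.
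\end{theorem}

\begin{proposition} \label{prop:cover}
There is a $\kappa>0$ such that, if $V$ is large and $p\leq V^\kappa$, then $\CF_K$ is a union of sets $B(x_1),\dots,B(x_s)$ with $s\ll|\CF_K|\,p^{2-2n}\log p$. The constants do not depend on $q$.
\end{proposition}
\begin{proof}
Choose $x=x_0k$ at random, with $x_0$ uniform in a set of representatives for $\CF_{K_*}$ and $k$ Haar distributed in $K_*^q$. This gives the invariant probability measure on $I(\QQ)\backslash I(\AA_f)/J_C$. So each $[xh_W]$ is uniformly distributed in $\CF_K$. Call $x$ {\em bad} if $[xh_W]=[xh_{W'}]$ for some $W\neq W'$.

If $x$ is bad, there is a $\gamma\in I(\QQ)$ such that $y=x_0^{-1}\gamma x_0$ satisfies
\begin{equation} \label{eq:collision}
k^{-1}yk\in h_{W'}J_CK^qh_W^{-1}.
\end{equation}
As $k$, $W$ and $W'$ vary, this confines $y$ to $p^{O(1)}$ cosets of $J_CK_*^q$. Each coset contains at most one element of $x_0^{-1}I(\QQ)x_0$. So for fixed $x_0$ only $p^{O(1)}$ elements $\gamma$ can occur. Fix one of them.

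The element $\gamma$ is not central. Otherwise its component in $\GL_{n+1}(\QQ_p)$ would be a scalar of unit determinant, and (\ref{eq:collision}) would force $W=W'$. Put
$$\gamma'=\gamma^{n+1}\operatorname{Nrd}(\gamma)^{-1}\in I^{\rm der}(\QQ),\qquad y'=x_0^{-1}\gamma'x_0.$$
Here the reduced norm is regarded as an element of the center. The element $\gamma$ is semisimple and its eigenvalues are congruent to $1$ modulo $3$, so $\Ad\gamma$ has infinite order. Thus $\gamma'$ is not central either. Since $K_\Sigma=U_\Sigma Z'$, condition (\ref{eq:collision}) implies
\begin{equation} \label{eq:collision2}
(k^{-1}y'k)_\Sigma\in U_\Sigma.
\end{equation}

Let $\theta\in F$ be the trace of $1-\Ad\gamma'$ on the $F$-vector space $\Lie I^{\rm der}$. As $I^{\rm der}(\RR)$ is compact, $\theta$ is nonzero and its real conjugates are bounded. By (\ref{eq:collision}), $p^b\theta$ is an algebraic integer for some $b=O(1)$. If $r\mid N$ and $y''$ is any $K_*$-conjugate of $y'_\Sigma$, then $r^{\lambda_r(y'')}$ divides $\theta$ at some place above $r$. Hence
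$$\prod_{r\mid N}r^{\lambda_r(y'')}\leq|N_{F/\QQ}(p^b\theta)|\leq p^{O(1)}.$$
Apply Theorem~\ref{thm:FL} on each coset of $U_{*,\Sigma}$ in $K_{*,\Sigma}$. It shows that (\ref{eq:collision2}) holds with probability at most $p^{O(1)}N^{-\epsilon}$. Summing over $\gamma$, we get a bound of the same form for the probability that $x$ is bad. Put $g=|\Gr|$. By (\ref{eq:level}), this probability is at most $1/g$ if $\kappa$ is small and $V$ is large. In particular some $x$ is not bad, so $g\leq|\CF_K|$.

Now choose the $x_i$ greedily. Suppose that a proportion $\beta\geq2/g$ of $\CF_K$ is still uncovered. The expected number of uncovered elements of $B(x)$ is at least $g(\beta-1/g)\geq g\beta/2$. So one more set multiplies $\beta$ by at most $1-g/(2|\CF_K|)$. After $O(|\CF_K|\,g^{-1}\log g)$ steps fewer than $2|\CF_K|/g$ elements remain, and we cover each of them by a set of its own.
\end{proof}

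We can now state the main results. In both, $\Gamma_0$ is any cocompact congruence lattice in $\SU(n,1)$.

\begin{theorem} \label{thm:main1}
Let $n\geq3$. There are $c_0,\delta>0$, depending only on $\Gamma_0$, such that for every congruence subgroup $\Gamma$ of $\Gamma_0$ and every prime $l$,
$$\dim H_1(\Gamma,\FF_l)\leq c_0\,[\Gamma_0:\Gamma]^{1-\delta}.$$
Equivalently, $H_1(\Gamma,\ZZ)$ is generated by at most this many elements.
\end{theorem}

\begin{theorem} \label{thm:main2}
Let $n\geq4$. There are $c_0,\delta>0$, depending only on $\Gamma_0$, such that for every congruence subgroup $\Gamma$ of $\Gamma_0$,
$$\log|H_1(\Gamma,\ZZ)_{\tor}|\leq c_0\,[\Gamma_0:\Gamma]^{1-\delta}.$$
\end{theorem}

\section{Proof of the main theorems} \label{sec:proof}

We first reduce to subgroups of $\Gamma_*$. The index $j$ of $\Gamma'=\Gamma\cap\Gamma_*$ in $\Gamma$ is bounded, and the cokernel of $H_1(\Gamma',\ZZ)\to H_1(\Gamma,\ZZ)$ has order at most $j$. So Theorem~\ref{thm:main1} for $\Gamma'$ implies it for $\Gamma$. By transfer, $jH_1(\Gamma,\ZZ)_{\tor}$ lies in the image of $H_1(\Gamma',\ZZ)_{\tor}$. If $H_1(\Gamma,\ZZ)$ has $d$ generators, its torsion therefore has order at most $j^d|H_1(\Gamma',\ZZ)_{\tor}|$. This gives the same reduction for Theorem~\ref{thm:main2}.

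So let $\Gamma$ be as in section~\ref{sec:basic}. We may assume that $V$ is large, since $\Gamma_*$ has finitely many subgroups of each index. By (\ref{eq:level}) and the Chebotarev density theorem for $\tilde E$, there are two inert primes $q\ll\log V$ outside $\Sigma$, and two split primes $p\in[V^\kappa/2,V^\kappa]$ outside $\Sigma$. Arrange them into two disjoint pairs $(p,q)$. Every prime $l$ avoids one of the pairs, so it suffices to fix a pair and treat all $l\nmid pq$.

Choose $x_1,\dots,x_s$ as in Proposition~\ref{prop:cover}. By (\ref{eq:mass}) and Lemma~\ref{lem:components},
\begin{equation} \label{eq:count}
s\,|\PP|\leq t\,V^{1-\kappa(n-2)+o(1)}.
\end{equation}
Since the $B(x_i)$ cover $\CF_K$, the map
$$\bigoplus_{i=1}^s\ZZ[\Gr]\otimes H_1(C,\ZZ_l)\to M_l,\qquad (W\otimes z)_i\mapsto(f_{x_ih_W})_*z,$$
is surjective. Now $f_{x_ih_W}$ is the composite of $f_{x_i}:C\to\oX_{K(p)}$ with $R_{h_W}$. So by Corollary~\ref{cor:radon} this map factors through a surjection
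\begin{equation} \label{eq:gens}
\bigoplus_{i=1}^s\operatorname{im}(\rho)\otimes H_1(C,\ZZ_l)\to M_l.
\end{equation}
Thus $M_l$ is generated by at most $s|\PP|q^2$ elements, and $M_l^0$ by at most $s|\PP|q^2/t$. By (\ref{eq:count}) and Corollary~\ref{cor:coker},
$$\dim H_1(\Gamma,\FF_l)\leq V^{1-\kappa(n-2)+o(1)}+O(\log V).$$
This proves Theorem~\ref{thm:main1}.

For Theorem~\ref{thm:main2} we must also control the relations among the generators (\ref{eq:gens}), in a way that is independent of $l$. Assume $n\geq4$. Call an integer vector or matrix {\em small} if its entries are at most $\exp(q^{O(1)})$ in absolute value.

\begin{lemma} \label{lem:lattice}
There is an action of $\Aut(C)$ by small matrices on $L=\ZZ^{2q(q-1)}$ such that, for every $l\neq q$, there is an equivariant isomorphism $L\otimes\ZZ_l\cong H_1(C,\ZZ_l)^2$.
\end{lemma}
\begin{proof}
The curve $C$ is superspecial~\cite{Ek}: its Jacobian is a power of a supersingular elliptic curve $\mathcal E$. Take $L=\Hom(\mathcal E,\operatorname{Jac}C)$. Then $L\otimes\ZZ_l=\Hom(T_l\mathcal E,T_l\operatorname{Jac}C)$, which gives the isomorphism. The principal polarizations give $L$ the integral, positive definite, invariant form $\operatorname{Trd}(a^\dagger b)$, of discriminant $q^{q(q-1)}$. By Minkowski's reduction theory $L$ has a basis with small Gram matrix. The inner products of the basis vectors with their images under an isometry are then small, so by Cramer's rule the matrix of the isometry is small.
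\end{proof}

\begin{lemma} \label{lem:local}
Let $Y$ be the surface of Lemma~\ref{lem:surface}, and identify each $C_u$ with $C$ in any way. There is a set of small vectors in $\bigoplus_uL$ that, for every $l\neq q$, spans a submodule of finite index in the kernel of the surjection $\bigoplus_uL\otimes\ZZ_l\to H_1(Y,\ZZ_l)^2$.
\end{lemma}
\begin{proof}
Fix a rational line $\Pi_1$. For each rational point $u\notin\Pi_1$, choose a rational line $\Pi$ that avoids both $u$ and $\Pi_1$. Use the projections $\pi_{u'}$, for $u'\in\Pi$, as coordinates on $H_1(Y,\ZZ_l)$. Restrict the surjection to the summands indexed by $u$ and by the points of $\Pi_1$. By Lemma~\ref{lem:surface}, each block of its matrix is zero or is given by an automorphism of $C$. So it is a small integer matrix, independent of $l$, and its square submatrix indexed by $\Pi_1$ is nonsingular.

Cramer's rule now gives small vectors in the kernel, supported on $\{u\}\cup\Pi_1$, whose $u$-components span $L\otimes\QQ$. Take these vectors for all $u$. They span the kernel rationally, because the summands indexed by $\Pi_1$ map injectively.
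\end{proof}

For each $\sigma\in\CF_K$ choose a pair $(i_\sigma,W_\sigma)$ with $\sigma=[x_{i_\sigma}h_{W_\sigma}]$, and put $f_\sigma=f_{x_{i_\sigma}h_{W_\sigma}}$. For each surface $Y_\Lambda\times\{g^q\}$ in the uniformization, identify its curves $C_u$ with $C$ so that each maps to $\oX_K$ by some $f_\sigma$. The vectors of Lemma~\ref{lem:local} then give elements of $\bigoplus_{\sigma}L$, which we call the {\em local relations}.

\begin{lemma} \label{lem:global}
For $l\neq q$, the local relations span a submodule of finite index in the kernel of $\bigoplus_\sigma L\otimes\ZZ_l\to M_l^2$.
\end{lemma}
\begin{proof}
They lie in the kernel by construction. By duality it remains to prove the following. Let $c_\sigma\in H^1(C,\QQ_l)$ be classes which, on each surface $Y_\Lambda\times\{g^q\}$, are the restrictions of one class on that surface. Then they are the pullbacks of one class on $\oX_K$.

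The strata outside $Z_2$ are smooth and affine of dimension at least three, so $H^1(\oX_K,\QQ_l)=H^1(Z_2,\QQ_l)$. Since $n\geq4$, the set $Z_2$ is supersingular. It is the image of the $Y_\Lambda\times\{g^q\}$ of dimension at most two, and $I(\QQ)$ permutes these freely.

Each point of $\CM_{\rm red}$ lies on a smallest $Y_\Lambda$. So the constant sheaf on $Z_2$ has a resolution whose $a$-th term is the sum, over $I(\QQ)$-orbits of chains $\Lambda_0\subsetneq\dots\subsetneq\Lambda_a$, of the direct images of the constant sheaves on $Y_{\Lambda_0}$. This gives a spectral sequence
$$E_1^{a,b}=\bigoplus H^b(Y_{\Lambda_0},\QQ_l)\Longrightarrow H^{a+b}(Z_2,\QQ_l).$$
The $c_\sigma$, together with their unique extensions to the surfaces, define an element of $E_2^{0,1}$. The finitely many varieties and maps involved are defined over a finite field, and $E_1^{a,b}$ is pure of weight $b$. Hence the differential $E_2^{0,1}\to E_2^{2,0}$ is zero, and our element comes from $H^1(Z_2,\QQ_l)$.
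\end{proof}

We now finish the proof. Put
$$Q=\bigoplus_{i=1}^s\operatorname{im}(\rho)\otimes L\ \subset\ \bigoplus_{i=1}^s\ZZ[\PP]\otimes L=\ZZ^d,\qquad d=2q(q-1)s|\PP|.$$
Define $\iota:\bigoplus_\sigma L\to Q$ by sending $z$ in the summand $\sigma$ to $(\rho(W_\sigma)\otimes z)_{i_\sigma}$. Let $R\subset Q$ be generated by:
\begin{itemize}
\item the images under $\iota$ of the local relations, and
\item for each pair $(i,W)$ and each basis vector $z$ of $L$, the element $(\rho(W)\otimes z)_i-(\rho(W_\sigma)\otimes\alpha z)_{i_\sigma}$. Here $\sigma=[x_ih_W]$, and $\alpha\in\Aut(C)$ is chosen so that $f_{x_ih_W}=f_\sigma\circ\alpha$.
\end{itemize}
For $l\nmid pq$, two copies of (\ref{eq:gens}) give a surjection $(Q/R)\otimes\ZZ_l\to M_l^2$. The relations of the second kind show that $\iota$ maps onto $Q/R$, so by Lemma~\ref{lem:global} this surjection has finite kernel. It is therefore surjective on torsion subgroups, and
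$$\prod_{l\nmid pq}|(M_l^0)_{\tor}|^{2t}\leq|(Q/R)_{\tor}|\leq|(\ZZ^d/R)_{\tor}|.$$

Each listed generator of $R$ has Euclidean length at most $b=p\exp(q^{O(1)})$ in $\ZZ^d$. The order of $(\ZZ^d/R)_{\tor}$ divides every nonzero minor of maximal size in the matrix of generators. By Hadamard's inequality it is at most $b^d$. Since $\log b=V^{o(1)}$, the estimate (\ref{eq:count}) and Corollary~\ref{cor:coker} give
$$\sum_{l\nmid pq}\log|H_1(\Gamma,\ZZ_l)_{\tor}|\leq\frac{d\log b}{2t}+O(\log V)\leq V^{1-\kappa(n-2)+o(1)}+O(\log V).$$
Adding the bounds for the two pairs $(p,q)$ proves Theorem~\ref{thm:main2}.

\section{Appendix: Hecke-invariant characters}

It remains to bound the characters of Definition~\ref{def:inv}. The method is modelled on that of Prasad and Rapinchuk~\cite{PR}, who use approximation in maximal tori to prove centrality of congruence kernels. Since our set $S$ contains only inert places, we give the argument in full.

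\begin{theorem} \label{thm:appendix}
The Hecke-invariant characters of $\Gamma$ form a group of order at most $V^{O(1)}$.
\end{theorem}

Let $T$ be a maximal $F$-torus of $G_1$. The group $\Gal(\overline F/\tilde E)$ acts on $X_*(T)$ through the Weyl group, and we call $T$ {\em generic} if its image is the whole Weyl group.

\begin{lemma} \label{lem:torus}
Let $T$ be generic, let $S$ be as in Definition~\ref{def:inv}, and let $U_T$ be an open subgroup of $T(\AA_{F,f})$. Put $T_S=T(\AA_{F,f})\cap G_S$. Then the finite group $T(\AA_{F,f})/T(F)T_SU_T$ is killed by $e$.
\end{lemma}
\begin{proof}
Let $F'$ be the splitting field of $T$ over $\tilde E$. It is Galois over $F$, of degree $e/2$. Let $\chi$ be a character of the finite group, and let $\lambda$ be a coroot. By class field theory we may view $\psi=\chi\circ N_{F'/F}\circ\lambda$ as a character of $\Gal(\overline F/F')$.

An element of $\Gal(\overline F/F)$ that induces complex conjugation on $\tilde E$ acts on $X_*(T)$ by the negative of an element of the Weyl group. By genericity we can choose such an element $\sigma$ that acts by the negative of the reflection in $\lambda$. Then $\sigma$ has order two on $F'$. It fixes $\lambda$, so $\psi(\sigma\tau\sigma^{-1})=\psi(\tau)$ for all $\tau\in\Gal(\overline F/F')$.

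By the Chebotarev density theorem, in any finite Galois extension of $F$ containing $F'$ the element $\tau\sigma$ is a Frobenius at some $w\in S$. Its square is then a Frobenius at a place of $F'$ above $w$. Since $\chi$ is trivial on $T(F_w)$, we get
$$1=\psi((\tau\sigma)^2)=\psi(\tau)^2\psi(\sigma^2)$$
for all $\tau$. Hence $\psi^2=1$. The coroots generate $X_*(T)$, so $\chi^2\circ N_{F'/F}=1$. It follows that $\chi^{2[F':F]}=1$.
\end{proof}

Let $\mathcal C$ be the congruence kernel, that is, the kernel of the map from the profinite completion of $\Gamma_*$ onto $U_*$. Its group of continuous characters is
$$\mathcal H=\varinjlim_{U'}\Hom(G(\QQ)\cap U',\QQ/\ZZ).$$
The conjugation action of $G(\QQ)$ on $\mathcal H$ extends to a smooth action of $G(\AA_f)$. We write $[c]$ for the class of a character $c$ in $\mathcal H$.

\begin{lemma} \label{lem:fixed}
If $c$ is Hecke-invariant, then $[c]$ is fixed by $\CN$.
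\end{lemma}
\begin{proof}
The stabilizer of $[c]$ is open. So it suffices to show that it contains $y^e$, for each finite place $v$ and each element $y$ of a maximal torus $T_v$ of $G_1(F_v)$. We may assume $v\notin S$. Choose $g_0\in G(\QQ)\cap y^eU$, and put $U'=U\cap y^eUy^{-e}$. We must show that
\begin{equation} \label{eq:conj}
c(g_0^{-1}\gamma g_0)=c(\gamma)
\end{equation}
for all $\gamma$ in some congruence subgroup. Both sides are characters of $G(\QQ)\cap U'$. So it is enough to prove (\ref{eq:conj}) for $\gamma\in G(\QQ)\cap\Omega$, where $\Omega$ is some nonempty open subset of $U'$.

Put $U'_v=U'\cap G_1(F_v)$. For each conjugacy class of the Weyl group choose a different place $w\neq v$, above a good split prime. Define $\Omega$ by the following open conditions.
\begin{itemize}
\item The component at $v$ is $U'_v$-conjugate to a regular element of $T_v\cap U'_v$.
\item The component at each chosen $w$ is regular semisimple, and its centralizer is an unramified torus whose Frobenius lies in the given class.
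\end{itemize}
Let $\gamma\in G(\QQ)\cap\Omega$, and let $T$ be its centralizer in $G_1$. The image of $\Gal(\overline F/\tilde E)$ meets every conjugacy class of the Weyl group, so $T$ is generic.

For some $k\in U'_v$ we have $kyk^{-1}\in T(F_v)$, and $ky^ek^{-1}\in y^eU=g_0U$. By Lemma~\ref{lem:torus} there is a $g\in T(F)\cap g_0UG_S$. Then $\eta=g_0^{-1}g$ lies in $G(\QQ)\cap G_SU$. Since $g$ commutes with $\gamma$, we have $\eta^{-1}(g_0^{-1}\gamma g_0)\eta=\gamma$. Now (\ref{eq:conj}) follows from Hecke-invariance.
\end{proof}

We can now prove Theorem~\ref{thm:appendix}. Let $\CK(\Gamma)$ be the group of characters $c$ of $\Gamma$ such that $[c]$ is fixed by $\CN$. By Lemma~\ref{lem:fixed} it suffices to bound $\CK(\Gamma)$. We bound the kernel of $\CK(\Gamma)\to\mathcal H$, and then the rank and exponent of its image.

The kernel is the group of continuous characters of $U$. The Lie algebra of $G$ is perfect, and remains so modulo almost all primes. So the closed commutator subgroup of $U$ contains a principal congruence subgroup of level $O(N^2)$. By (\ref{eq:level}), the kernel has order $V^{O(1)}$.

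The image is fixed by $U_*\subset\CN$. By the inflation--restriction sequence, its $l$-torsion has dimension at most
$$\dim H^1(\Gamma_*,\FF_l)+\dim H^2(U_*,\FF_l).$$
This is bounded independently of $l$, as one sees by applying the K\"unneth formula to $U_*=\prod_rU_{*,r}$. For large $r$ the group $G(\FF_r)$ is perfect with trivial Schur multiplier~\cite{St}, so the factors with $r$ large and $r\neq l$ contribute nothing in degrees one and two. If $r=l$ is large, the first congruence subgroup of $U_{*,r}$ is uniform, so its cohomology is an exterior algebra of bounded dimension. As $G(\FF_r)$ has boundedly many generators, the Hochschild--Serre spectral sequence bounds the contribution of this factor. Each of the finitely many remaining factors has finite $H^1$ and $H^2$, and these vanish for almost all $l$.

For the exponent, we first show that $\CK(\Gamma_*)$ is finite. Choose $g\in G(\QQ)\cap\CN$ that lies in no compact subgroup of $G(\AA_f)$. The group generated by $\Gamma_*$ and $g$ contains the Zariski dense lattice $\Gamma_*$ with infinite index, so it is dense in $\SU(n,1)$. For an abelian group $A$, consider the map
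$$\partial:\Hom(\Gamma_*,A)\to\Hom(\Gamma_*\cap g\Gamma_*g^{-1},A),\qquad(\partial c)(\gamma)=c(\gamma)-c(g^{-1}\gamma g).$$
It is injective for $A=\RR$. Indeed, the harmonic form representing an element of the kernel is invariant under $\Gamma_*$ and $g$, and the ball has no nonzero $\SU(n,1)$-invariant one-form. So $\partial$ has finite kernel for $A=\QQ/\ZZ$. It takes $\CK(\Gamma_*)$ into the finite group of continuous characters of $U_*\cap gU_*g^{-1}$. Hence $\CK(\Gamma_*)$ is finite.

Finally, if $c\in\CK(\Gamma)$, then the corestriction of $c$ to $\Gamma_*$ has class $V[c]$, and so lies in $\CK(\Gamma_*)$. Thus the image of $\CK(\Gamma)$ in $\mathcal H$ is killed by $V|\CK(\Gamma_*)|$. Since its rank is bounded, its order is $V^{O(1)}$. This proves Theorem~\ref{thm:appendix}.

\end{document}
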